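\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\oM}{\overline{M}}
\newcommand{\hw}{\widehat{\omega}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\Tm}{T_{[\omega_0]}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Complete K\"ahler-Ricci flows]{Existence and uniqueness of complete K\"ahler-Ricci flows on quasi projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

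\begin{abstract}
Let $(\oM,\eta)$ be a compact K\"ahler manifold, $D$ a simple normal crossing divisor and $M=\oM\setminus D$. We show that every closed positive current $\omega_0\in[\eta]$ with zero Lelong numbers is the initial value of a K\"ahler-Ricci flow on $M$ which is complete at all positive times less than the cohomological time $\Tm$. Chau, Li and Shen obtained completeness for a short time, for smooth $\omega_0$ bounded below by a cusp metric, and left completeness and uniqueness on the whole interval open. We show by an example that their pointwise lower bound can be lost long before $\Tm$, and we replace it by a lower bound for distances. Uniqueness holds without any hypothesis: on an arbitrary complex manifold, two K\"ahler-Ricci flows which are complete for $t>0$ and have the same initial current coincide. This extends theorems of Topping and Topping-Yin to all complex dimensions, and in the K\"ahler case it removes the assumptions on the initial data from a recent theorem of Huang and Peng.
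\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\oM$ be a compact connected complex manifold of dimension $n$ with a K\"ahler form $\eta$. Let $D\neq\emptyset$ be a reduced divisor with simple normal crossings, and put $M=\oM\setminus D$. This paper concerns the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial\omega(t)}{\partial t}=-\Ric(\omega(t)),\qquad \lim_{t\to0}\omega(t)=\omega_0
\end{equation}
on $M$, where $\omega_0=\eta+\ddb\varphi_0$ is a closed positive current on $\oM$.

On any connected complex manifold $X$, a \emph{complete solution} of \eqref{krf} will mean a smooth solution on $X\times(0,T)$ or $X\times(0,T]$ such that each $\omega(t)$ is a complete K\"ahler metric and $\omega(t)\to\omega_0$ as currents on $X$. No curvature bound is included in this definition, and $\omega_0$ need not be smooth or complete.

The model complete metrics on $M$ are the Carlson-Griffiths metrics $\hw$, which have cusps along $D$ (see \S\ref{sCG}). Lott and Zhang \cite{LZ} proved that the bounded curvature flow from such a metric exists up to the time
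\begin{equation}\label{Tmax}
\Tm:=\sup\{T:\ [\eta]+2\pi T\,(c_1(K_{\oM})+c_1(\mathcal O_D))\text{ is a K\"ahler class}\}.
\end{equation}
Chau, Li and Shen \cite{CLS} constructed solutions on $M\times[0,\Tm)$ from more general data. They take $D$ smooth and $\varphi_0\in C^\infty(M)$, and treat two cases.
\begin{enumerate}
\item[(a)] If $\varphi_0$ is bounded and $\omega_0\ge c\eta$, their solution is equivalent to $\hw$ for $t>0$, and it is unique among solutions with bounded potentials \cite[Theorem 1.1, Proposition 3.1]{CLS}.
\item[(b)] If $\omega_0\geq c\hw$ and $\varphi_0=o(\log\|S\|)$ near $D=\{S=0\}$, their solution dominates a multiple of $\hw$ for a short time depending on $c$ \cite[Theorem 1.2]{CLS}.
\end{enumerate}
In case (b) they leave open whether the solution remains complete, and whether it remains unique, on the rest of $[0,\Tm)$. We answer both questions affirmatively. In fact neither a lower bound for $\omega_0$ nor any smoothness of $\varphi_0$ is needed.

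We work with the scalar form of the flow. Given a smooth volume form $\mu$ and a smooth closed real $(1,1)$-form $\theta_0$ on $X$, this is
\begin{equation}\label{pma}
\dot\varphi=\log\frac{(\theta_t+\ddb\varphi)^n}{\mu},\qquad \theta_t:=\theta_0-t\Ric(\mu),
\end{equation}
where $\omega(t)=\theta_t+\ddb\varphi(t)$ is required to be positive. Our first result is the uniqueness theorem, in which the compactification plays no role.

\begin{thm}\label{Tuniq}
Let $X$ be a connected complex manifold and $\omega_0$ a closed positive $(1,1)$-current on $X$. Then any two complete solutions of \eqref{krf} on $X$ agree on their common interval of definition.
\end{thm}

\begin{rem}
In particular every smooth K\"ahler metric, complete or not, has at most one instantaneously complete K\"ahler-Ricci flow. The theorem compares flows which are K\"ahler for the given complex structure. It does not assert uniqueness among all Riemannian Ricci flows.
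\end{rem}

Our main result on $M$ is the following.

\begin{thm}\label{Tmain}
Let $\varphi_0\in Psh(\oM,\eta)$ have zero Lelong number at every point, and let $\omega_0=\eta+\ddb\varphi_0$. Then \eqref{krf} has a unique complete solution $\omega(t)$ on $M\times(0,\Tm)$. Moreover, if $\hw$ is a Carlson-Griffiths metric and $I\subset(0,\Tm)$ is compact, the following hold.
\begin{enumerate}
\item For each $p\in M$ there is a constant $C$ such that
\[
d_{\omega(t)}(p,x)\ge C^{-1}d_{\hw}(p,x)-C\qquad\text{for all }(x,t)\in M\times I.
\]
\item If $\omega_0$ is a smooth K\"ahler metric on an open set $V\subset M$, then $\omega(t)$ is smooth on $V\times[0,\Tm)$.
\item If $\varphi_0$ is bounded, then on $M\times I$ the metrics $\omega(t)$ are uniformly equivalent to $\hw$ and have bounded curvature.
\item In case {\rm(b)} above, the solution constructed in \cite{CLS} equals $\omega(t)$. It is therefore complete for all $t\in[0,\Tm)$.
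\end{enumerate}
\end{thm}

\begin{rem}
Parts (2) and (3) contain (a), and show that the hypothesis $\omega_0\ge c\eta$ is unnecessary there. By (3), the linear growth in (1) cannot be improved in general. We do not claim that $\Tm$ is the maximal existence time.
\end{rem}

One might expect to prove completeness in case (b) by extending the bound $\omega(t)\ge c(t)\hw$ to all $t<\Tm$. The next theorem shows that this is impossible.

\begin{thm}\label{Tex}
There is a K\"ahler surface $(\oM,\eta)$ with a smooth divisor $D=\{S=0\}$ and $\Tm=1$ which has the following property. For every $\e\in(0,1)$ there is $\varphi_0\in C^\infty(M)\cap Psh(\oM,\eta)$ with
\[
\omega_0\ge c\hw,\qquad -C\log\log^2\|S\|^2\le\varphi_0\le0
\]
for some $c,C>0$, whose complete solution satisfies $\inf_M\omega(t)^2/\hw^2=0$ for all $t\in(\e,1)$.
\end{thm}

We now compare these results with earlier work. Uniqueness of complete Ricci flows is due to Chen and Zhu \cite{CZ} when the curvature is bounded, and to Lee \cite{Le} when it is bounded by $C/t$. For $n=1$, Theorem \ref{Tuniq} was proved by Topping \cite{To} for smooth data and by Topping and Yin \cite{TY} for nonatomic measures. The closest result in higher dimensions is that of Huang and Peng \cite[Theorem 1.1]{HP1}. They prove uniqueness of instantaneously complete flows up to time $s$, assuming that $\omega_0$ is smooth and that
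\[
\Ric(\omega')\ge-C\omega',\qquad \omega_0\le C\omega',\qquad \omega_0-s\Ric(\omega')+\ddb u\ge c\omega'
\]
for some complete metric $\omega'$ and bounded smooth function $u$. Their theorem also covers Hermitian metrics which are K\"ahler outside a compact set, and we do not consider these. In \cite{HP2} they prove uniqueness of complete Riemannian flows from complete metrics with lower bounds on the Ricci curvature and the injectivity radius.

As in \cite{HP1}, our proof applies B.-L. Chen's scalar curvature estimate and localization argument \cite{Ch} to a quantity built from the potential. The new step is to compare the two solutions at \emph{independent times} and to maximize over both, in the spirit of the doubling of variables for viscosity solutions. This produces the quadratic term which the localization requires, with no reference metric.

As for existence, flows from currents with zero Lelong numbers which become smooth on $\oM$ were studied in \cite{GZ,DL}. Liu and Zhang \cite{LiZ1,LiZ2} obtain cusp flows as limits of conical flows. Di Nezza, Guedj and Lu \cite{DGL} show that divisorial singularities turn into cusps. Flows controlled by a complete reference metric are constructed in \cite{CL,HLT}. Ganguly \cite{Ga} constructs complete flows from currents with zero Lelong numbers on certain manifolds carrying a negatively curved K\"ahler metric. Our estimates in \S\ref{sapriori} follow the methods of \cite{GZ,CLS,DGL}. The new part of the proof of Theorem \ref{Tmain} is the distance estimate in \S\ref{sdist}. It comes from a weighted mean value inequality, which we derive from Bamler's heat kernel bounds \cite{Ba}.

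\section{Preliminaries}

\begin{defn}\label{notation}
For a K\"ahler-Ricci flow $\omega(t)$ we write
\[
\Delta=\tr_{\omega(t)}\ddb,\qquad \Box=\partial_t-\Delta,\qquad R=\tr_{\omega(t)}\Ric(\omega(t)).
\]
The metrics $g(t)=2\omega(t)(\cdot,J\cdot)$ solve $\partial_tg=-2\Ric(g)$ and have Laplacian $\Delta$ and scalar curvature $R$. Gradients, distances $d_t$, balls $B_t$ and the measure $dV_t=2^n\omega(t)^n/n!$ refer to $g(t)$.

A \emph{subsolution} of \eqref{pma} is a smooth function $\psi$ such that $\theta_t+\ddb\psi>0$ and $\dot\psi\le\log((\theta_t+\ddb\psi)^n/\mu)$.

$Psh(\oM,\eta)$ is the set of $\eta$-plurisubharmonic functions $\not\equiv-\infty$ on $\oM$, and $\mathcal O_D$ is the line bundle associated to $D$.

We fix a smooth nonincreasing function $\beta:[0,\infty)\to[0,1]$ with $\beta=1$ on $[0,1]$, $\beta=0$ on $[2,\infty)$ and $(\beta')^2\le C\beta$.
\end{defn}

\subsection{Carlson-Griffiths forms}\label{sCG}
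Let $D_k$ be the components of $D$, with defining sections $S_k$. Choose Hermitian metrics $h_k$ on $\mathcal O_{D_k}$, with curvature forms $\Theta_k$, and set
\[
y_k=-\log\|S_k\|^2_{h_k},\qquad y=\sum_k y_k,\qquad \rho=\sum_k\log y_k^2,\qquad \Theta=\sum_k\Theta_k .
\]
We always scale $h_k$ so that $y_k\ge4$. The function $y$ is proper on $M$, we have $\ddb y=\Theta$, and $0\le\rho\le C\log y$. Also
\begin{equation}\label{ddrho}
-\ddb\rho=2\sum_k\frac{i\partial y_k\wedge\bar\partial y_k}{y_k^2}-2\sum_k\frac{\Theta_k}{y_k}.
\end{equation}
Further scaling of the $h_k$ makes the last sum as small as we wish. Then $\hw=\eta-\ddb\rho$ is a complete K\"ahler metric on $M$, called a Carlson-Griffiths metric. Near a point where $D=\{z_1\cdots z_l=0\}$ it is equivalent to a product of $l$ Poincar\'e cusps and a Euclidean factor, so any two such metrics are equivalent. It has bounded geometry in quasi-coordinates, and in particular bounded curvature \cite{CG,Kob}. For $p\in M$ and any smooth volume form $\Omega$ on $\oM$, the local model gives
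\begin{equation}\label{CGfacts}
\Big|\log\frac{\hw^n}{e^y\Omega}+\rho\Big|\le C,\qquad |dy|_{\hw}\le Cy,\qquad d_{\hw}(p,\cdot)\le C\log y .
\end{equation}

\begin{thm}[{\cite[Theorem 8.19, Example 8.15]{LZ}}]\label{TLZ}
Let $\eta'\in[\eta]$ be a K\"ahler form on $\oM$. For all small $\e>0$, the form $\eta'-\e\,\ddb\rho$ is a K\"ahler metric equivalent to $\hw$. It is the initial value of a smooth K\"ahler-Ricci flow on $M\times[0,\Tm)$ whose curvature is bounded on compact time intervals.
\end{thm}

We will use the following standard mass bound.

\begin{lem}\label{Lmass}
Let $u\in C^\infty(M)$ be bounded above, let $A>0$, and let $\omega$ be a $(1,1)$-form with $0\le\omega\le A\eta+\ddb u$ on $M$. Then $\int_M\omega^k\wedge\eta^{n-k}\le A^k\int_{\oM}\eta^n$ for $0\le k\le n$.
\end{lem}

\begin{proof}
Choose $B>0$ with $\Theta\le B\eta$. For $\e>0$ we have $\omega\le(A+B\e)\eta+\ddb(u-\e y)$. Let $E\subset M$ be compact. The regularized maximum of $u-\e y$ and a sufficiently negative constant is smooth on $\oM$, is $(A+B\e)\eta$-plurisubharmonic, and equals $u-\e y$ near $E$. Stokes' theorem gives $\int_E\omega^k\wedge\eta^{n-k}\le(A+B\e)^k\int_{\oM}\eta^n$. Now let $\e\to0$ and let $E$ exhaust $M$.
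\end{proof}

\subsection{Approximation of the initial potential}

\begin{lem}\label{Lapprox}
Let $\varphi_0\in Psh(\oM,\eta)$ with $\sup\varphi_0=-1$. There are $\phi_j\in C^\infty(\oM)$ such that
\begin{equation}\label{phij}
\eta+\ddb\phi_j>0,\qquad \varphi_0\le\phi_j\le0,\qquad \phi_j\to\varphi_0\ \text{ in }L^1(\oM).
\end{equation}
If $\eta+\ddb\varphi_0$ is a smooth K\"ahler metric near a given point $x_0$, we may also arrange that $\phi_j\to\varphi_0$ smoothly near $x_0$.
\end{lem}

\begin{proof}
By \cite{De,BK} there are smooth $\eta$-plurisubharmonic functions $u_j$ decreasing to $\varphi_0$. For large $j$ we have $u_j\le-1/2$, and $\phi_j=(1-1/j)u_j$ satisfies \eqref{phij}.

For the last statement, take a small ball $B$ about $x_0$ and $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ near $x_0$. By Dini's theorem $\delta_j:=1/j+\sup_B(u_j-\varphi_0)\to0$. So $u_j'=\varphi_0+\delta_j(3\chi-1)$ is $\eta$-plurisubharmonic on $B$ for large $j$. We have $u_j'\le u_j-\delta_j$ near $\partial B$, and $u_j'\ge u_j+\delta_j$ where $\chi=1$. On $B$, replace $u_j$ by a regularized maximum of $u_j$ and $u_j'$ which equals the maximum where $|u_j-u_j'|\ge\delta_j$. Then multiply by $1-1/j$ as before.
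\end{proof}

\subsection{Heat kernel estimates}\label{sheat}
Let $g(t)$ be a complete Ricci flow with bounded curvature on $M\times[0,T]$, where $\dim_{\mathbb R}M=2n$. Then $R\ge-n/t$. Let $K(x,t;z,s)$ be the heat kernel of $\Box$. For $s<t$ the measure $d\nu_{x,t;s}=K(x,t;\cdot,s)\,dV_s$ has total mass one. Since the heat kernel is minimal, every smooth $u$ which is bounded below and has $\Box u\ge0$ on $M\times[s,t]$ satisfies
\begin{equation}\label{super}
\int_Mu(\cdot,s)\,d\nu_{x,t;s}\le u(x,t).
\end{equation}
If $\Box w=0$ and $0<w\le1$ on $M\times(\tau,T]$, then Q. Zhang's gradient estimate (\cite{Zh}, see also \cite[\S3]{CMZ1}) says that
\begin{equation}\label{zhang}
|\nabla\log w|^2\le\frac{-\log w}{t-\tau}.
\end{equation}
The pointed Nash entropy is defined by
\[
\mathcal N_{x,t}(t-s)=-\int_M\log K(x,t;\cdot,s)\,d\nu_{x,t;s}-n\log(4\pi(t-s))-n .
\]
It is nonpositive, and nonincreasing in $t-s$.

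\begin{thm}[Bamler]\label{TBam}
Fix $\tau\in(0,T/2)$ and put $N(x,t)=\mathcal N_{x,t}(t-\tau)$. There is $C=C(n,\tau,T)$ such that for all $(x,t)\in M\times[2\tau,T]$:
\begin{enumerate}
\item $|\nabla N|\le C$ and $\Box N\le0$;
\item $K(x,t;\cdot,s)\le C(t-s)^{-n}e^{-N(x,t)}$ for $\tau\le s<t$;
\item $\Vol_tB_t(x,\sqrt{t-\tau})\le Ce^{N(x,t)}$.
\end{enumerate}
\end{thm}

These are Theorems 5.9, 7.1 and 8.1 of \cite{Ba}, applied with the bound $R\ge-n/\tau$ on $[\tau,T]$. In (2) we have also used the monotonicity of $\mathcal N_{x,t}$. The paper \cite{Ba} is written for compact manifolds. For complete flows with bounded curvature, see \cite[\S\S3--4]{MZ}, \cite[\S3]{CMZ1} and \cite{CMZ2}. What matters for us is that $C$ does not depend on the curvature bound.

\section{Proof of Theorem \ref{Tuniq}}

\subsection{A comparison principle}
Let $\varphi$ solve \eqref{pma} on $X\times(0,T]$, and suppose that each $\omega(t)$ is complete. Chen's estimate \cite[Corollary 2.3]{Ch}, which requires no curvature bound, gives $R\ge-n/t$. Since $\ddot\varphi=-R$,
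\begin{equation}\label{concave}
t\mapsto\varphi(x,t)-nt\log t\quad\text{is concave for each }x\in X.
\end{equation}
Hence $\varphi(x,0):=\lim_{t\to0}\varphi(x,t)$ exists in $[-\infty,\infty)$. Define
\[
P(x,t,s)=\varphi(x,t)+(s-t)\dot\varphi(x,t)+n\Big(s\log\frac st-s+t\Big),
\]
which is continuous on $X\times(0,T]\times[0,T]$. A concave function lies below its tangent lines, so
\begin{equation}\label{tangent}
\varphi(x,0)\le \varphi(x,t)-t\dot\varphi(x,t)+nt=P(x,t,0).
\end{equation}

\begin{prop}\label{Pcomp}
Let $\varphi$ be as above, and let $\psi$ be a subsolution of \eqref{pma} on $X\times(0,T]$ such that
\begin{equation}\label{init}
\limsup_{(x',s)\to(x,0)}\psi(x',s)\le\varphi(x,0)\qquad\text{for all }x\in X.
\end{equation}
Then $\psi(x,s)\le P(x,t,s)$ for all $x\in X$ and $s,t\in(0,T]$. In particular, taking $s=t$, we have $\psi\le\varphi$.
\end{prop}

No growth condition is imposed on $\varphi$ or $\psi$.

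\begin{proof}
\emph{Step 1: a differential inequality.}
Put $\omega'(s)=\theta_s+\ddb\psi(s)$ and
\[
G(x,t,s)=\psi(x,s)-P(x,t,s).
\]
The operator $\Box$ of $\omega(t)$ will act in the variables $(x,t)$. Since $\ddb\dot\varphi=\Ric(\mu)-\Ric(\omega(t))$, we have
\begin{align*}
\ddb G&=\omega'(s)-\omega(t)+(s-t)\Ric(\omega(t)),\\
\partial_tG&=(s-t)R+\frac{ns}{t}-n,\\
\partial_sG&=\dot\psi(s)-\dot\varphi(t)-n\log\frac st\le\log\frac{\omega'(s)^n}{\omega(t)^n}-n\log\frac st .
\end{align*}
The scalar curvature cancels in $\Box G$. By the arithmetic-geometric mean inequality,
\begin{equation}\label{HJ}
\Box G=\frac{ns}t-\tr_{\omega(t)}\omega'(s)\le\frac{ns}{t}\big(1-e^{\partial_sG/n}\big).
\end{equation}
Fix $\e>0$ and let $Q=(G-\e)/s$. Then $s\,\partial_sQ=\partial_sG-Q$, so \eqref{HJ} gives
\begin{equation}\label{quad}
\Box Q\le\frac nt\big(1-e^{Q/n}\big)\le-\frac{Q^2}{2nt}\qquad\text{wherever }Q>0\text{ and }\partial_sQ\ge0 .
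\end{equation}

\emph{Step 2: a cutoff function.}
Fix $p\in X$ and $\tau\in(0,T)$, and let $d(x,t)=d_t(p,x)$. Given $t_0\in[\tau,T]$ and $r>0$, the closed $g(t_0)$-ball of radius $3r$ about $p$ is compact, and $g(t)\to g(t_0)$ uniformly on it as $t\to t_0$. So $B_t(p,r)\subset B_{t_0}(p,2r)$ for $t$ near $t_0$. It follows that $d$ is continuous and proper on $X\times[\tau,T]$.

In particular the Ricci curvature is bounded on $\{d\le1\}$. By Perelman's estimate \cite[Lemma 8.3(a)]{Pe}, we have $\Box d\ge-C$ on $\{d>1\}$ in the barrier sense. That is, at each such point $d$ is touched from above by a smooth function $\tilde d$ with $\Box\tilde d\ge-C$ and $|\nabla\tilde d|=1$ at that point. For $r\ge2$ the function $\zeta=\beta(d/r)$ therefore has compact support in $X\times[\tau,T]$, and
\begin{equation}\label{cutoff}
\Box\zeta+2\frac{|\nabla\zeta|^2}{\zeta}\le\frac{C}{r}\qquad\text{where }\zeta>0.
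\end{equation}
Here $C$ is independent of $r$, and the inequality is understood for the smooth function $\beta(\tilde d/r)$ which touches $\zeta$ from below.

\emph{Step 3: the maximum principle.}
Let $\lambda(t)=\log(t/\tau)$ and consider $Z=\lambda\zeta Q$ on $X\times[\tau,T]\times(0,T]$. By \eqref{tangent}, \eqref{init} and compactness, $G<\e$ on the support of $\zeta$ for all sufficiently small $s$. Hence, if $Z$ is positive somewhere, it attains its maximum at a point with $t>\tau$, $s>0$, $\zeta>0$ and $Q>0$.

At this point $\partial_sQ\ge0$, also when $s=T$, and $\nabla Q=-Q\nabla\zeta/\zeta$. By \eqref{quad} and \eqref{cutoff},
\[
0\le\Box Z\le\frac{\zeta Q}{t}-\frac{\lambda\zeta Q^2}{2nt}+\frac{C\lambda Q}{r}.
\]
Multiplying by $2nt/Q$, we obtain $\max Z\le2n(1+CT\lambda(T)/r)$. Letting $r\to\infty$ gives
\[
Q(x,t,s)\le\frac{2n}{\log(t/\tau)}\qquad\text{for all }x\in X,\ t\in(\tau,T],\ s\in(0,T].
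\]
Now let $\tau\to0$ to get $G\le\e$, and then let $\e\to0$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{Tuniq}}
It remains to pass from the initial current to an initial potential.

\begin{lem}\label{Lpot}
Let $\omega(t)$ be a complete solution of \eqref{krf} on $X\times(0,T]$, and let $\mu$ be a smooth volume form. Then $\omega(t)=\theta_t+\ddb\varphi(t)$ for some $\theta_0$ and some solution $\varphi$ of \eqref{pma}. The function $\varphi(\cdot,0)$ is quasi-plurisubharmonic and locally integrable, $\omega_0=\theta_0+\ddb\varphi(\cdot,0)$, and \eqref{init} holds with $\psi=\varphi$.
\end{lem}

\begin{proof}
Take $\theta_0=\omega(T)+T\Ric(\mu)$ and $\varphi(t)=\int_T^t\log(\omega(s)^n/\mu)\,ds$. Then $\omega(t)$ and $\theta_t+\ddb\varphi(t)$ agree at $t=T$ and have the same time derivative.

Let $B$ be a ball which is relatively compact in a coordinate chart, with Euclidean form $\omega_E$. By \eqref{concave}, the time derivative of $\varphi-nt\log t$ is at least its value at $T$, hence at least $-C$ on $B$. So the continuous functions $\varphi(t)-nt\log t+Ct$ decrease to $\varphi(\cdot,0)$ on $B$ as $t\downarrow0$. This gives \eqref{init} with $\psi=\varphi$.

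On $B$ we also have $\dot\varphi\le\tr_{\omega_E}\omega(t)+C$. The integral of the right side over $B$ stays bounded as $t\to0$, because the positive forms $\omega(t)$ converge as currents. Thus $\int_B\varphi(t)\,\omega_E^n\ge-C$, and $\varphi(t)\to\varphi(\cdot,0)$ in $L^1(B)$ by monotone convergence. Since $\ddb\varphi(t)\ge-C\omega_E$ on $B$, the remaining statements follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tuniq}]
Let $\omega(t)$ and $\omega'(t)$ be complete solutions on $X\times(0,T]$. Apply Lemma \ref{Lpot} to both, with the same $\mu$, to obtain $(\theta_0,\varphi)$ and $(\theta_0',\varphi')$. Then $\ddb(\varphi(\cdot,0)-\varphi'(\cdot,0))=\theta_0'-\theta_0$ is smooth. By elliptic regularity there is a smooth $f$ with $\varphi(\cdot,0)=\varphi'(\cdot,0)+f$ almost everywhere. Both sides are quasi-plurisubharmonic, so they are equal everywhere.

The function $\psi=\varphi'+f$ satisfies $\omega'(t)=\theta_t+\ddb\psi$. It solves the same equation as $\varphi$ and has the same initial value. Proposition \ref{Pcomp} gives $\psi\le\varphi$, and by symmetry $\varphi\le\psi$.
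\end{proof}

\section{Proof of Theorem \ref{Tmain}}

We obtain the solution as a limit of flows with bounded curvature, and we prove a distance estimate for these flows which survives in the limit. The following choices are in force throughout the section.

\begin{ass}\label{A1}
Normalize $\sup\varphi_0=-1$ and fix $0<T<\tT<\Tm$. Choose a smooth volume form $\Omega$ on $\oM$ so that
\[
\theta_t=\eta+t(\Theta-\Ric(\Omega))
\]
is K\"ahler on $\oM$ for $0\le t\le\tT$. Then scale the $h_k$ so that, for some $c_0,C>0$,
\begin{equation}\label{ref}
c_0b\,\hw\le\theta_t-b\,\ddb\rho\le C\hw\qquad\text{for }0\le t\le\tT,\quad 0\le b\le\tT+1 .
\end{equation}
We consider \eqref{pma} on $M$ with $\theta_0=\eta$ and $\mu=e^y\Omega$.
\end{ass}

The first choice is possible by \eqref{Tmax} and the $\partial\bar\partial$-lemma, and the second by \eqref{ddrho}.

\subsection{Approximate solutions $\omega_j(t)$}
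Let $\phi_j$ be any sequence satisfying \eqref{phij}. By Theorem \ref{TLZ} there are $\e_j\in(0,1/j)$ and complete flows $\omega_j(t)$ with bounded curvature on $M\times[0,\tT]$ such that $\omega_j(0)=\eta+\ddb(\phi_j-\e_j\rho)$. We have $\omega_j(t)=\theta_t+\ddb\varphi_j(t)$, where
\[
\varphi_j(t)=\phi_j-\e_j\rho+\int_0^t\log\frac{\omega_j(s)^n}{\mu}\,ds
\]
solves \eqref{pma}. For fixed $j$ the metrics $\omega_j(t)$ are uniformly equivalent to $\hw$. So by \eqref{CGfacts},
\begin{equation}\label{qual}
|\varphi_j+(t+\e_j)\rho|+|\dot\varphi_j+\rho|+|\Delta y|+|\nabla\log y|\le C_j\quad\text{on }M\times[0,\tT].
\end{equation}
Constants without a subscript $j$ will be independent of $j$.

\subsection{A priori estimates for $\omega_j(t)$}\label{sapriori}

\begin{lem}\label{LC0}
The following estimates hold.
\begin{enumerate}
\item $\varphi_j+(t+\e_j)\rho\le C$ on $M\times[0,\tT]$.
\item For each small $\sigma>0$ there is $C_\sigma$ such that
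\begin{align}
\varphi_j&\ge\varphi_j(0)-2ty+nt\log t-C_\sigma t&&\text{on }M\times(0,\sigma],\label{low1}\\
\varphi_j&\ge\psi_\sigma:=-2\sigma y-(1+t)(\rho+C_\sigma)&&\text{on }M\times[\sigma,\tT],\label{low2}
\end{align}
and $\psi_\sigma$ is a subsolution of \eqref{pma}.
\item If $\varphi_0$ is bounded, then $\varphi_j+(t+\e_j)\rho\ge-C$ on $M\times[0,\tT]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $0\le b<\e_j$. The function $\varphi_j+(t+b)\rho-At$ is nonpositive at $t=0$, and tends to $-\infty$ at $D$ uniformly in $t$ by \eqref{qual}. At a maximum with $t>0$ we would have $\omega_j\le\theta_t-(t+b)\ddb\rho\le C\hw$, and hence $A\le\dot\varphi_j+\rho\le C$ by \eqref{CGfacts}. Choose $A$ larger than this constant, and let $b\to\e_j$.

(2) We adapt a subsolution from \cite{GZ} (see also \cite[\S1]{DGL}). Take $\sigma$ so small that $\theta_\sigma-2\sigma\Theta\ge\eta/2$ and $2\sigma\Theta\le c_0\hw/2$. By Yau's theorem \cite{Ya} there are $v_j\in C^\infty(\oM)$ and constants $a_j>0$ with
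\[
(\tfrac12\eta+\ddb v_j)^n=a_je^{-\phi_j/\sigma}\Omega,\qquad \tfrac12\eta+\ddb v_j>0,\qquad \sup v_j=0 .
\]
We have $1\le e^{-\phi_j/\sigma}\le e^{-\varphi_0/\sigma}$. Since $\varphi_0$ has zero Lelong numbers, the last function is in $L^2(\oM)$ by Skoda's theorem \cite[Theorem 2.50]{GZb}. So $|\log a_j|\le C_\sigma$ and the densities are bounded in $L^2$. Ko\l odziej's estimate \cite{Ko} then gives $|v_j|\le C_\sigma$. For $0<t\le\sigma$ put
\[
\psi=\Big(1-\frac t\sigma\Big)\varphi_j(0)+\frac t\sigma v_j-2ty+nt\log t-At .
\]
Then
\[
\theta_t+\ddb\psi=\Big(1-\frac t\sigma\Big)\omega_j(0)+\frac t\sigma(\theta_\sigma-2\sigma\Theta+\ddb v_j)\ge\frac t\sigma(\tfrac12\eta+\ddb v_j).
\]
Therefore
\begin{align*}
\log\frac{(\theta_t+\ddb\psi)^n}{\mu}&\ge n\log t-\frac{\phi_j}\sigma-y-C_\sigma,\\
\dot\psi&\le n\log t-\frac{\phi_j}{\sigma}+\frac\rho\sigma-2y+n-A .
\end{align*}
As $\rho/\sigma\le y+C_\sigma$, the function $\psi$ is a subsolution for some $A$ independent of $j$. Proposition \ref{Pcomp} gives $\varphi_j\ge\psi$. Since $\varphi_j(0)\le0$, this proves \eqref{low1}. It also gives $\varphi_j(\sigma)\ge-2\sigma y-C_\sigma$.

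By \eqref{ref} we have $\theta_t+\ddb\psi_\sigma\ge c_0\hw/2$, while $\dot\psi_\sigma=-\rho-C_\sigma$. After enlarging $C_\sigma$, the function $\psi_\sigma$ is a subsolution by \eqref{CGfacts}, and it lies below $\varphi_j$ at $t=\sigma$. Proposition \ref{Pcomp}, with initial time $\sigma$, gives \eqref{low2}.

(3) By \eqref{ref} and \eqref{CGfacts}, the function $-(t+\e_j)\rho+nt\log t-A(1+t)$ is a subsolution for large $A$. Its initial value is at most $\varphi_j(0)$ if $A\ge\sup|\varphi_0|$. Apply Proposition \ref{Pcomp} again.
\end{proof}

\begin{lem}\label{Ldot}
For all $\tau\in(0,T)$ and $\delta>0$,
\[
|\varphi_j|+|\dot\varphi_j|\le\delta y+C_{\tau,\delta}\qquad\text{on }M\times[\tau,T].
\]
If $\varphi_0$ is bounded, then also $|\dot\varphi_j+\rho|\le C_\tau$ on $M\times[\tau,T]$.
\end{lem}

\begin{proof}
Since $\sigma$ in Lemma \ref{LC0} is arbitrarily small and $\rho\le C\log y$, we have $|\varphi_j|\le\delta y+C_{\tau,\delta}$ on $M\times[\tau/2,\tT]$ for every $\delta>0$. A concave function $f$ on $[\tau/2,\tT]$ satisfies $|f'|\le C_\tau\sup|f|$ on $[\tau,T]$. By \eqref{concave} this applies to $\varphi_j-nt\log t$ at each point of $M$, which proves the first claim. For the second, apply it to $\varphi_j+(t+\e_j)\rho-nt\log t$.
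\end{proof}

Following Tian and Zhang \cite{TZ}, we introduce
\[
W_j=\varphi_j+(\tT-t)\dot\varphi_j+nt .
\]
From $\Box\varphi_j=\dot\varphi_j-n+\tr_{\omega_j}\theta_t$, $\Box\dot\varphi_j=\tr_{\omega_j}\partial_t\theta_t$ and Lemma \ref{Ldot}, we get
\begin{equation}\label{W}
\Box W_j=\tr_{\omega_j}\theta_{\tT},\qquad |W_j|\le\delta y+C_{\tau,\delta}\quad\text{on }M\times[\tau,T]
\end{equation}
for every $\delta>0$.

\begin{lem}\label{Ltrace}
For $\tau\in(0,T)$ we have $e^{-C_\tau y}\hw\le\omega_j\le e^{C_\tau y}\hw$ on $M\times[\tau,T]$. If $\varphi_0$ is bounded, then $C_\tau^{-1}\hw\le\omega_j\le C_\tau\hw$ there.
\end{lem}

\begin{proof}
Let $u=\tr_{\omega_j}\hw$. The parabolic Schwarz lemma \cite{ST} gives $\Box\log u\le K_0u$, where $K_0\ge0$ depends only on the curvature of $\hw$. Let $F=W_j+(\tT+\e_j)\rho+\delta y$. By \eqref{W} and \eqref{ref}, there are $c,\delta_0>0$ such that $\Box F\ge cu$ whenever $0<\delta\le\delta_0$. With $A=(K_0T+1)/c$ we obtain
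\[
\Box\big((t-\tau/2)\log u-AF\big)\le\log u-u<0\qquad\text{on }M\times[\tau/2,T].
\]
For fixed $j$, the function in parentheses tends to $-\infty$ at $D$ uniformly in $t$. Its maximum is thus attained at $t=\tau/2$, and
\[
(t-\tau/2)\log u\le A\big(F-\inf_MF(\cdot,\tau/2)\big).
\]
Taking $\delta=\delta_0$ and using \eqref{W} gives $\log u\le C_\tau y$ for $t\ge\tau$. If $\varphi_0$ is bounded, then $|F-\delta y|\le C_\tau$ by Lemmas \ref{LC0} and \ref{Ldot}, and letting $\delta\to0$ gives $u\le C_\tau$. The upper bounds for $\omega_j$ follow from Lemma \ref{Ldot} and
\[
\tr_{\hw}\omega_j\le nu^{n-1}\frac{\omega_j^n}{\hw^n}\le Cu^{n-1}e^{\dot\varphi_j+\rho}.\qedhere
\]
\end{proof}

Finally, Lemma \ref{Lmass} and Lemma \ref{LC0}(1) give
\begin{equation}\label{mass}
\int_M\omega_j(t)^k\wedge\eta^{n-k}\le C\qquad\text{for }0\le k\le n,\quad 0\le t\le\tT .
\end{equation}

\subsection{The distance estimate}\label{sdist}
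When $\varphi_0$ is unbounded, the lower bound in Lemma \ref{Ltrace} is far too weak to imply completeness. We use the following estimate instead.

\begin{thm}\label{Tdist}
Let $p\in M$ and $0<3\tau<T$. There is $C$, independent of $j$, such that
\[
\log y(x)\le C\big(1+d_{\omega_j(t)}(p,x)\big)\qquad\text{for all }(x,t)\in M\times[3\tau,T].
\]
\end{thm}

The proof has three ingredients. Up to bounded factors, $y$ is both a subsolution and a supersolution of the heat equation. By \eqref{mass} it satisfies a weighted $L^1$ bound. A mean value inequality then turns the $L^1$ bound into a pointwise one.

In this subsection we drop the index $j$ from $\omega_j$ and $W_j$, and we use the notation of \S\ref{sheat} for the flow $\omega_j(t)$. Let $L\ge\min_My$ be a parameter. Constants $C,C_0,C_1,\kappa$ may depend on $\tau$, but not on $j$ or $L$.

\begin{lem}\label{Lsub}
For $x\in M$ and $\tau\le s<t\le T$ we have
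\begin{equation}\label{ymean}
\int_My\,d\nu_{x,t;s}\le C_1y(x),
\end{equation}
where $C_1\geq 1$. Moreover there is a continuous function $U\ge0$ on $M\times[\tau,T]$ such that
\begin{equation}\label{U}
\tfrac12y-CL\le U\le\tfrac32(y-3L)_+,\qquad U(x,t)\le\int_MU(\cdot,s)\,d\nu_{x,t;s}.
\end{equation}
\end{lem}

\begin{proof}
Choose $B>0$ with $\pm\Theta\le B\theta_{\tT}$, and put $F^\pm=y\pm BW$. Since $\Box y=-\tr_\omega\Theta$, it follows from \eqref{W} that
\[
\Box F^+\ge0,\qquad \Box F^-\le0,\qquad \tfrac12y-C_0\le F^\pm\le\tfrac32y+C_0
\]
on $M\times[\tau,T]$. Applying \eqref{super} to $F^+$ gives \eqref{ymean}.

By \eqref{qual} there is $A_j$ such that
\begin{equation}\label{barriers}
\Box(e^{A_jt}y^2)\ge0,\qquad \Box(e^{A_jt}y^{-1})\ge0 .
\end{equation}
In particular $y^2$ is $\nu_{x,t;s}$-integrable, by \eqref{super}. For $\e>0$ the function $\e e^{A_jt}y^2-F^-$ is bounded below, so \eqref{super} applies to it as well. Letting $\e\to0$ gives $F^-(x,t)\le\int F^-(\cdot,s)\,d\nu_{x,t;s}$. Hence $U=(F^--C_0-\frac92L)_+$ satisfies \eqref{U}.
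\end{proof}

Our weight is the solution of the heat equation
\[
w(x,t)=\int_M\beta(y/L)\,d\nu_{x,t;\tau},\qquad w(\cdot,\tau)=\beta(y/L).
\]
We have $0<w\le1$ for $t>\tau$. Since $\beta(y/L)\le2L/y$, \eqref{barriers} and \eqref{super} give
\begin{equation}\label{wdecay}
yw\le C_jL .
\end{equation}

\begin{lem}\label{LL1}
For $\tau\le t\le T$ we have $\int_MUw\,dV_t\le C$.
\end{lem}

\begin{proof}
Let $\gamma\ge0$ be a smooth function on $\mathbb R$ with compact support in $[2L,\infty)$, such that $|\gamma'|\le1$ and $\int|\gamma''|\le4$. Let $\Gamma$ be the $C^2$ function which vanishes near $+\infty$ and has $\Gamma''=|\gamma''|$. Then $|\Gamma'|\le4$, and
\[
|\Delta(\gamma(y))|\le|\Delta y|+\Gamma''(y)|\nabla y|^2\le5|\Delta y|+\Delta(\Gamma(y)).
\]
The function $\Gamma(y)$ has compact support in $M$, and $|\Delta y|\le C\tr_\omega\eta$. So by \eqref{mass},
\[
\int_M|\Delta(\gamma(y))|\,dV_t\le C\int_M\eta\wedge\omega^{n-1}\le C .
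\]
Using $\Box w=0$, $0\le w\le1$ and $R\ge-n/\tau$, we find
\[
\frac d{dt}\int_M\gamma(y)w\,dV_t=\int_M\big(\Delta(\gamma(y))-R\gamma(y)\big)w\,dV_t\le C+\frac n\tau\int_M\gamma(y)w\,dV_t .
\]
At $t=\tau$ we have $\gamma(y)w=0$. Hence $\int\gamma(y)w\,dV_t\le C$ on $[\tau,T]$, with $C$ independent of $\gamma$. By mollifying tent functions, we can write $r\mapsto(r-3L)_+$ as a pointwise limit of such functions $\gamma$. The lemma follows from Fatou's lemma and \eqref{U}.
\end{proof}

\begin{lem}\label{Lmv}
On $M\times[3\tau,T]$ we have $y\le C\big(L+w^{-3}e^{-3N}\big)$.
\end{lem}

\begin{proof}
Put $\ell=1-\log w-N$. Both $-\log w$ and $-N$ are nonnegative, and $\Box\log w=|\nabla\log w|^2$. So \eqref{zhang} and Theorem \ref{TBam}(1) give a constant $\kappa$ with
\begin{equation}\label{ell}
|\nabla\ell|^2\le\kappa\ell,\qquad\Box\ell\ge-\kappa\ell\qquad\text{on }M\times[2\tau,T].
\end{equation}
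Define
\[
\Lambda=\sup_{M\times[2\tau,T]}(t-2\tau)^n\,Ue^{-3\ell}.
\]
This is finite by \eqref{wdecay}, because $Ue^{-3\ell}\le\frac32yw$. In view of \eqref{U}, it suffices to prove that $\Lambda\le C$.

Fix $(x,t)$ with $2\tau<t\le T$, and set
\[
\ell_0=\ell(x,t),\qquad a=\min\Big\{\frac12,\frac1{30\kappa T}\Big\},\qquad s=t-\frac{a(t-2\tau)}{\ell_0},\qquad \nu=\nu_{x,t;s}.
\]
Then $s-2\tau\ge(t-2\tau)/2$. For $t'\in[s,t]$ let $q(t')=4+30\kappa(t'-s)$, so that $4\le q\le4+1/\ell_0\le5$. By \eqref{ell},
\[
\Box e^{q\ell}\ge\big(30\kappa-\kappa q-\kappa q^2\big)\ell e^{q\ell}\ge0\qquad\text{on }M\times[s,t].
\]
In the following integrals all functions are evaluated at time $s$. By \eqref{super} we have $\int e^{4\ell}d\nu\le e^{4\ell_0+1}$. The definition of $\Lambda$ then gives
\begin{equation}\label{half1}
\int_MUe^{\ell}\,d\nu\le\frac{\Lambda}{(s-2\tau)^n}\int_Me^{4\ell}\,d\nu\le\frac{C\Lambda\,e^{4\ell_0}}{(t-2\tau)^n}.
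\end{equation}
On the other hand $e^{-\ell}\le w$ and $-N(x,t)\le\ell_0$. By Theorem \ref{TBam}(2) and Lemma \ref{LL1},
\begin{equation}\label{half2}
\int_MUe^{-\ell}\,d\nu\le\frac{Ce^{\ell_0}}{(t-s)^n}\int_MUw\,dV_s\le\frac{C\ell_0^ne^{\ell_0}}{(t-2\tau)^n}\le\frac{Ce^{2\ell_0}}{(t-2\tau)^n}.
\end{equation}
Now \eqref{U}, \eqref{half1}, \eqref{half2} and the Cauchy-Schwarz inequality yield
\[
U(x,t)^2\le\int_MUe^{\ell}\,d\nu\int_MUe^{-\ell}\,d\nu\le\frac{C\Lambda\,e^{6\ell_0}}{(t-2\tau)^{2n}}.
\]
Taking the supremum over $(x,t)$, we obtain $\Lambda^2\le C\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tdist}]
Fix $t\in[3\tau,T]$ and put $Y=y+e^{-3N(\cdot,t)}$. We claim that
\begin{equation}\label{doubling}
Y(x)\le CY(x')\qquad\text{whenever }d_t(x,x')\le1 .
\end{equation}
Take $L=2C_1y(x')$. By \eqref{ymean} and Markov's inequality,
\[
w(x',t)\ge\nu_{x',t;\tau}(\{y\le L\})\ge\tfrac12 .
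\]
By \eqref{zhang}, the function $\sqrt{1-\log w(\cdot,t)}$ has gradient bounded by $C$. Hence $w(x,t)\ge C^{-1}$. Also $|N(x,t)-N(x',t)|\le C$ by Theorem \ref{TBam}(1). So \eqref{doubling} follows from Lemma \ref{Lmv}.

Applying \eqref{doubling} repeatedly along a minimizing geodesic, we get
\[
\log y(x)\le\log Y(x)\le\log Y(p)+C(1+d_t(p,x)).
\]
By Lemma \ref{Ltrace}, the metrics $\omega_j(t)$ are uniformly equivalent to $\hw$ on a fixed neighborhood of $p$. Thus $\Vol_tB_t(p,\sqrt{t-\tau})\ge C^{-1}$, and Theorem \ref{TBam}(3) gives $Y(p)\le C$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{Tmain}}
If a K\"ahler-Ricci flow is uniformly equivalent to the Euclidean metric on a coordinate cylinder, then all its derivatives are bounded on smaller cylinders \cite{SW}. So by Lemmas \ref{Ldot} and \ref{Ltrace}, a subsequence of $\varphi_j$ converges smoothly on compact subsets of $M\times(0,T]$ to a solution $\varphi$ of \eqref{pma}. Let $\omega(t)=\theta_t+\ddb\varphi(t)$.

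\smallskip
\emph{The initial condition.}
We have $\dot\varphi_j\le\tr_\eta\omega_j+C$. By \eqref{mass} it follows that $\int\varphi_j(t)\,\eta^n\le\int\varphi_j(0)\,\eta^n+Ct$. Since $y\in L^1(\oM)$, Lemma \ref{Ldot} and dominated convergence give
\[
\int_M\varphi(t)\,\eta^n\le\int_M\varphi_0\,\eta^n+Ct .
\]
From \eqref{low1}, with $\sigma$ fixed, we also have $\varphi(t)\ge\varphi_0-2ty+nt\log t-Ct$ for small $t$. These two inequalities imply that $\varphi(t)\to\varphi_0$ in $L^1(\oM)$. Hence $\omega(t)\to\omega_0$ as currents on $M$.

\smallskip
\emph{Completeness, uniqueness and {\rm(1)}.}
The $\omega_j(t)$-length of any fixed path from $p$ to $x$ converges to its $\omega(t)$-length. So Theorem \ref{Tdist} gives
\[
\log y(x)\le C\big(1+d_{\omega(t)}(p,x)\big)\qquad\text{on }M\times[3\tau,T].
\]
As $y$ is proper and $\tau$ is arbitrary, $\omega(t)$ is complete for all $t\in(0,T]$. Together with \eqref{CGfacts}, the same inequality proves (1).

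By Theorem \ref{Tuniq}, $\omega(t)$ is independent of the sequence $\phi_j$ and of the choices in Assumption \ref{A1}. Letting $T\to\Tm$, we obtain a complete solution on $M\times(0,\Tm)$, and it is unique.

\smallskip
\emph{Proof of {\rm(2)}.}
Let $x_0\in V$. By Lemma \ref{Lapprox} we may choose $\phi_j$ so that $\omega_j(0)\to\omega_0$ smoothly near $x_0$. We use the following form of pseudolocality \cite[Theorem 1.2]{Lu}. Suppose a complete flow with bounded curvature has, at time $0$, $|\Rm|\le r^{-2}$ on $B_0(x,r)$ and $\Vol_0B_0(x,r)\ge vr^{2n}$. Then $|\Rm|(x,t)\le(\e_0r)^{-2}$ for $t\le(\e_0r)^2$, where $\e_0=\e_0(n,v)>0$.

This bounds the curvature of $\omega_j(t)$, uniformly in $j$, on a fixed neighborhood of $(x_0,0)$ in $M\times[0,T]$. The derivatives of the initial curvature are also uniformly bounded near $x_0$. Shi's local estimates, in the form \cite[Theorem 3.29]{MT}, then bound all derivatives of the curvature up to $t=0$ on a smaller neighborhood. Integrating the flow equation gives uniform bounds for all derivatives of $\omega_j$ there. So $\omega$ is smooth near $(x_0,0)$.

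\smallskip
\emph{Proof of {\rm(3)}.}
The equivalence with $\hw$ follows from Lemma \ref{Ltrace}. The curvature bound follows from the interior estimates of \cite{SW}, applied in the quasi-coordinates of $\hw$.

\smallskip
\emph{Proof of {\rm(4)}.}
The growth condition in (b) implies that $\varphi_0$ has zero Lelong numbers. Write the solution of \cite{CLS} as $\omega'(t)=\theta_t+\ddb\varphi'(t)$, where $\varphi'$ solves \eqref{pma} and $\varphi'(0)=\varphi_0$. The potential used in \cite{CLS} is $\varphi'+t\rho$, up to a bounded function. The lower bound in \cite[Theorem 4.1]{CLS}, whose parameter $\widetilde\beta$ may be taken arbitrarily small, therefore gives
\begin{equation}\label{CLSlow}
\varphi'\ge-\delta y-C_\delta\quad\text{on }M\times[0,T],\qquad\text{for every }\delta>0 .
\end{equation}
Proposition \ref{Pcomp} gives $\varphi'\le\varphi$ on $M\times(0,T]$. Since $\omega'(t)$ is complete for small $t$, it also gives $\varphi'=\varphi$ on $M\times(0,\sigma]$ for some small $\sigma>0$.

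For $\lambda\in(0,1)$ let $u=(1-\lambda)\varphi+\lambda\psi_\sigma$ on $M\times[\sigma,T]$. This is a subsolution, by the concavity of $\log\det$. By \eqref{low2} we have $u\le\varphi'$ at $t=\sigma$. Moreover $u\le C-2\lambda\sigma y$, so $u-\varphi'\to-\infty$ at $D$ uniformly in $t$, by \eqref{CLSlow}. The ordinary maximum principle now gives $u\le\varphi'$. Letting $\lambda\to0$, we conclude that $\varphi'=\varphi$. This completes the proof of Theorem \ref{Tmain}. \qed

\section{Proof of Theorem \ref{Tex}}

Let $\Sigma$ be an elliptic curve and $o\in\Sigma$, and take
\[
\oM=\Sigma\times\mathbb P^1,\qquad D=\{o\}\times\mathbb P^1 .
\]
On the line bundle of $o$ choose a Hermitian metric whose curvature form $\omega_\Sigma$ is a flat K\"ahler metric, scaled so that $y\ge4$. Thus $y$ is a function on $\Sigma\setminus\{o\}$ with $\ddb y=\omega_\Sigma$. Put $\xi=\log y$, so that $\rho=2\xi$. The form
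\[
\hw_\Sigma=\omega_\Sigma-\ddb\rho=(1-2/y)\,\omega_\Sigma+2i\partial\xi\wedge\bar\partial\xi
\]
is a cusp metric on $\Sigma\setminus\{o\}$. Let $z$ be the affine coordinate on $\mathbb P^1$, and set
\[
\omega_{FS}=\ddb\log(1+|z|^2),\qquad \eta=3\omega_\Sigma+2\omega_{FS},\qquad \mu=e^y\,\omega_\Sigma\wedge\omega_{FS}.
\]
Then $\theta_t=(3+t)\omega_\Sigma+(2-2t)\omega_{FS}$, so $\Tm=1$.

Given $\e\in(0,1)$, let $m=2-\e$ and define smooth functions on $M$ by
\[
f=\log\frac{1+y|z|^2}{1+|z|^2},\qquad \varphi_0=m(f-\xi)-\rho .
\]
On fibers close to $D$, the form $\omega_0$ concentrates a fraction $m/2$ of the area near $z=0$. Since $0\le f\le\xi$, we have $-2\rho\le\varphi_0\le0$.

If $v$ is a local potential of $\omega_\Sigma$, then $v$ and $v-\xi$ are subharmonic. So $\log(e^v|z|^2+e^{v-\xi})$ is plurisubharmonic, which means that $\ddb(f-\xi)\ge-\omega_\Sigma-\omega_{FS}$. Therefore
\[
\omega_0\ge\hw_\Sigma+\e\,\omega_{FS}\ge c\hw .
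\]
Being bounded above, $\varphi_0$ extends to an element of $Psh(\oM,\eta)$, and it has zero Lelong numbers. Let $\omega(t)$ be the complete solution from Theorem \ref{Tmain}, and let $\varphi$ be its potential with $\varphi(0)=\varphi_0$. For each $T<1$, the function $\varphi$ is smooth and bounded above on $M\times[0,T]$, by Theorem \ref{Tmain}(2) and Lemma \ref{LC0}(1).

\begin{lem}\label{Lbarrier}
There is a constant $A$ such that on $M\times[0,1)$,
\[
\varphi\le\Psi:=(2-2t)f+(t-m)\xi-(1+t)\rho+At .
\]
\end{lem}

\begin{proof}
A direct computation gives
\[
\omega_{FS}+\ddb f=\frac{y|z|^2}{1+y|z|^2}\,\ddb\xi+\alpha,
\]
where
\[
\alpha=\frac{y}{(1+y|z|^2)^2}\,i(dz+z\partial\xi)\wedge\overline{(dz+z\partial\xi)} .
\]
The form $\alpha$ is smooth and semipositive on $M$. It satisfies $\alpha^2=0$ and $\hw_\Sigma\wedge\alpha=e^{\xi-2f}\,\hw_\Sigma\wedge\omega_{FS}$. For $t\in[0,1)$ and $\delta\in(0,1)$ we have
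\[
\theta_t+\ddb(\Psi+\delta y)\le C\hw_\Sigma+2\alpha,
\]
with $C$ independent of $t$, $\delta$ and $A$.

Fix $T<1$. The function $\varphi-\Psi-\delta y$ tends to $-\infty$ at $D$ uniformly in $t\in[0,T]$. At $t=0$ it equals $-\e f-\delta y<0$. At a maximum with $t>0$ we would have $\omega(t)\le C\hw_\Sigma+2\alpha$, and hence
\[
\xi-2f-\rho+A=\dot\Psi\le\dot\varphi\le\log\frac{4C\,\hw_\Sigma\wedge\alpha}{\mu}\le\xi-2f-\rho+C' .
\]
Choose $A>C'$. Then $\varphi\le\Psi+\delta y$, and we let $\delta\to0$ and $T\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tex}]
On the curve $\{z=\infty\}$ we have $f=\xi$ and $\varphi_0=-\rho$. There, \eqref{tangent} and Lemma \ref{Lbarrier} give
\[
t\dot\varphi\le\Psi-\varphi_0+2t=(\e-t)\xi-t\rho+(A+2)t .
\]
By \eqref{CGfacts}, it follows that along this curve
\[
\frac{\omega(t)^2}{\hw^2}\le Ce^{\dot\varphi+\rho}\le C\,y^{(\e-t)/t}.
\]
For $t>\e$ the right side tends to zero at $D$.
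\end{proof}

\begin{thebibliography}{CMZ2}

\bibitem[Ba]{Ba} R. H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[BK]{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem[CG]{CG} J. Carlson and P. Griffiths, \emph{A defect relation for equidimensional holomorphic mappings between algebraic varieties}, Ann. of Math. 95 (1972).

\bibitem[CMZ1]{CMZ1} P.-Y. Chan, Z. Ma and Y. Zhang, \emph{Ancient Ricci flows with asymptotic solitons}, arXiv:2106.06904.

\bibitem[CMZ2]{CMZ2} P.-Y. Chan, Z. Ma and Y. Zhang, \emph{A local Sobolev inequality on Ricci flow and its applications}, arXiv:2111.05517.

\bibitem[CL]{CL} A. Chau and M.-C. Lee, \emph{The K\"ahler Ricci flow around complete bounded curvature K\"ahler metrics}, arXiv:1904.02233.

\bibitem[CLS]{CLS} A. Chau, K.-F. Li and L. Shen, \emph{K\"ahler-Ricci flow of cusp singularities on quasi projective varieties}, Adv. Math. 339 (2018); arXiv:1708.02717.

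\bibitem[Ch]{Ch} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem[CZ]{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem[De]{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DGL]{DGL} E. Di Nezza, V. Guedj and C. H. Lu, \emph{K\"ahler-Ricci flow: from divisors to cusps}, arXiv:2606.15816.

\bibitem[DL]{DL} E. Di Nezza and C. H. Lu, \emph{Uniqueness and short time regularity of the weak K\"ahler-Ricci flow}, Adv. Math. 305 (2017).

\bibitem[Ga]{Ga} S. Ganguly, \emph{Steinness and complete expanding K\"ahler-Ricci solitons}, arXiv:2611.25227.

\bibitem[GZ1]{GZ} V. Guedj and A. Zeriahi, \emph{Regularizing properties of the twisted K\"ahler-Ricci flow}, J. Reine Angew. Math. 729 (2017).

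\bibitem[GZ2]{GZb} V. Guedj and A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem[HLT]{HLT} S. Huang, M.-C. Lee and L.-F. Tam, \emph{Instantaneously complete Chern-Ricci flow and K\"ahler-Einstein metrics}, Calc. Var. Partial Differential Equations 58 (2019).

\bibitem[HP1]{HP1} S. Huang and Z. Peng, \emph{Strong uniqueness for instantaneously complete Chern-Ricci flow}, arXiv:2610.08233.

\bibitem[HP2]{HP2} S. Huang and Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem[Kob]{Kob} R. Kobayashi, \emph{K\"ahler-Einstein metric on an open algebraic manifold}, Osaka J. Math. 21 (1984).

\bibitem[Ko]{Ko} S. Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).

\bibitem[Le]{Le} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, preprint, 2025.

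\bibitem[LiZ1]{LiZ1} J. Liu and X. Zhang, \emph{Cusp K\"ahler-Ricci flow on compact K\"ahler manifold}, arXiv:1705.05129.

\bibitem[LiZ2]{LiZ2} J. Liu and X. Zhang, \emph{Limit behavior of the twisted conical K\"ahler-Ricci flow with change in the cone angle}, arXiv:2406.04590.

\bibitem[LZ]{LZ} J. Lott and Z. Zhang, \emph{Ricci flow on quasiprojective manifolds}, Duke Math. J. 156 (2011).

\bibitem[Lu]{Lu} P. Lu, \emph{A local curvature bound in Ricci flow}, Geom. Topol. 14 (2010).

\bibitem[MZ]{MZ} Z. Ma and Y. Zhang, \emph{Perelman's entropy on ancient Ricci flows}, arXiv:2101.01233.

\bibitem[MT]{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Mathematics Monographs 3, 2007.

\bibitem[Pe]{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[SW]{SW} M. Sherman and B. Weinkove, \emph{Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. 257 (2012).

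\bibitem[ST]{ST} J. Song and G. Tian, \emph{The K\"ahler-Ricci flow on surfaces of positive Kodaira dimension}, Invent. Math. 170 (2007).

\bibitem[TZ]{TZ} G. Tian and Z. Zhang, \emph{On the K\"ahler-Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B 27 (2006).

\bibitem[To]{To} P. M. Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. 19 (2015).

\bibitem[TY]{TY} P. M. Topping and H. Yin, \emph{Uniqueness of Ricci flows from nonatomic Radon measures on Riemann surfaces}, Proc. Lond. Math. Soc. 128 (2024).

\bibitem[Ya]{Ya} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem[Zh]{Zh} Q. S. Zhang, \emph{Some gradient estimates for the heat equation on domains and for an equation by Perelman}, Int. Math. Res. Not. (2006).

\end{thebibliography}

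\end{document}
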